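\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ric}{\operatorname{ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bE}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hn}{\widehat\nabla}

\begin{document}

\title{Frame Flow and Rank Rigidity for Weakly Pinched Manifolds of High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brin conjectured that the frame flow of a closed negatively curved manifold is ergodic whenever the holonomy group is $SO(n)$. In even dimensions the pinching criteria for ergodicity in the literature stop at $1/4$. We prove the conjecture for every pinching constant, however small, provided that the dimension is large and that the curvature is close to isotropic in an averaged sense. The pinching constant may tend to zero like a power of $1/n$. For example, there is a $\gamma>0$ such that, for large $n$, a closed manifold with $K\le -1$ and $\Ric\ge -(n-1)-n^\gamma$ has ergodic frame flow unless its universal cover is K\"ahler or quaternion-K\"ahler. For the same class of manifolds we extend Constantine's non-extremal rank rigidity theorem: a parallel field of curvature $-a^2$ along each geodesic forces local symmetry. The proof subtracts two Weitzenb\"ock formulas so as to cancel the twisting term of the Pestov identity, which is the term that calls for pinching.
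\end{abstract}

\section{Introduction}

A rank rigidity theorem recognizes locally symmetric spaces by the presence, along every geodesic, of a field that makes a prescribed curvature with it. The theorems of Ballmann \cite{Ba} and Burns--Spatzier \cite{BS} treat the value $0$ when $K\le0$. Hamenst\"adt \cite{Ha} treats the value $-1$ when $K\le-1$, and Connell, Nguyen and Spatzier \cite{CNS} treat it when $-1\le K\le-1/4$. Constantine \cite{Co} showed that the prescribed value need not be extremal if the frame flow is ergodic. In that case one parallel field of curvature $-a^2$ along each geodesic of a closed negatively curved manifold forces constant curvature. The reach of his theorem is therefore set by what is known about ergodicity.

Brin and Gromov \cite{BG} proved that the frame flow is ergodic in all odd dimensions other than $7$. In the remaining dimensions ergodicity was obtained under strong pinching by Brin--Karcher \cite{BK} and Burns--Pollicott \cite{BP}. Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS} lowered the constants to between $0.27$ and $0.63$, and Zhang and Zhang \cite{ZZ} recently reached strict $1/4$-pinching. At $1/4$, K\"ahler and quaternion-K\"ahler manifolds appear and ergodicity can fail. Brin's holonomy conjecture \cite[Conjecture 2.9]{Br} predicts that reduced holonomy is the only cause of such a failure, whatever the pinching.

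We prove this prediction for arbitrarily weak pinching in high dimension, under a hypothesis that concerns only averages of many sectional curvatures. Let $-\kappa(x)$ be the mean sectional curvature at $x\in M$. To an orthonormal basis $e_1,\dots,e_n$ of $T_xM$ attach the symmetric matrix with zero diagonal and with entries
\begin{equation}\label{matrix}
K(e_i,e_j)+\kappa(x),\qquad i\ne j .
\end{equation}
Define the \emph{anisotropy} $\alpha(M)$ to be the least $\alpha$ such that the eigenvalues and the row sums of all these matrices have absolute value at most $\alpha n$. Individual entries may be large while $\alpha(M)$ is small. Complex and quaternionic hyperbolic manifolds, for instance, have $\alpha(M)=O(1/n)$. All manifolds below are smooth, connected and oriented.

\begin{thmone}
There is an absolute constant $p$ with the following property. Let $M$ be a closed $n$-manifold, and suppose that for some $\Lambda\ge1$
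\begin{equation}\tag{$*$}\label{star}
-\Lambda\le K\le-1,\qquad n\ge(2\Lambda)^p,\qquad \alpha(M)\le(2\Lambda)^{-p}.
\end{equation}
Then the frame flow of $M$ is ergodic unless the universal cover $\tilde M$ is K\"ahler or quaternion-K\"ahler. In particular it is ergodic if the holonomy group is $SO(n)$.
\end{thmone}

It is classical that the flow is not ergodic in the two excluded cases. The bound on $\alpha(M)$ holds as soon as most eigenvalues of each Jacobi operator are close to a common value. The others may lie anywhere in $[-\Lambda,-1]$.

\begin{corone}
Let $M$ be a closed $n$-manifold with $-\Lambda\le K\le-1$ and $n\ge(2\Lambda)^p$, and put $\varepsilon=\frac12(2\Lambda)^{-p}$. Suppose that there is a function $c$ on $M$ such that, for each unit vector $v\in T_xM$, the eigenvalues $\mu_i(v)$ of the Jacobi operator on $v^\perp$ satisfy
\[ \sum_i|\mu_i(v)-c(x)|\le\varepsilon n .\]
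This is so if $\Ric\ge-(1+\varepsilon)(n-1)$, and also if $\Ric\le-(\Lambda-\varepsilon)(n-1)$. Then \eqref{star} and the conclusion of Theorem 1 hold.
\end{corone}

Since the dependence on $\Lambda$ is polynomial, the lower bound on sectional curvature can be replaced by a bound on Ricci curvature.

\begin{cortwo}
There are $\gamma>0$ and $n_0$ such that \eqref{star} and the conclusion of Theorem 1 hold for every closed manifold of dimension $n\ge n_0$ with $K\le-1$ and $\Ric\ge-(n-1)-n^\gamma$.
\end{cortwo}

Such metrics can have pinching of order $n^{-\gamma}$ and an indefinite curvature operator (section \ref{sec:conclusion}). Our second theorem carries Constantine's result over to this setting. The frame flow is no longer always ergodic, and the complex and quaternionic hyperbolic spaces now occur in the conclusion.

\begin{thmtwo}
Let $M$ be a closed manifold satisfying \eqref{star}, and let $a>0$. If every geodesic of $M$ carries a parallel unit normal field making sectional curvature $-a^2$ with it, then $M$ is locally symmetric.
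\end{thmtwo}

We start from the reduction in \cite{CLMS}: a non-ergodic frame flow leaves invariant a subbundle of the normal bundle, whose projector is a polynomial in the unit tangent vector. In \cite{CLMS} and \cite{ZZ} the leading term of this polynomial is studied with the twisted Pestov identity of \cite{GPSU}. That identity has a favorable term and a twisting term, and pinching is what makes the first dominate the second. In section \ref{sec:degree} we cancel the twisting term against a second Weitzenb\"ock formula. The price is a divergence with the wrong sign. Two successive divergences of the projector have scalar coefficients, and we control the result by an inequality of Ne\v cas type whose constant does not depend on $n$. It follows that the projector is quadratic. Section \ref{sec:quadratic} shows that a quadratic projector comes from a K\"ahler or quaternion-K\"ahler structure, and section \ref{sec:rank} proves Theorem 2.

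\section{Notation and background}\label{sec:background}

Throughout, $M$ is closed and $-\Lambda\le K\le-1$. We write $s\lesssim t$ if $s\le(2\Lambda)^ct$ for an absolute constant $c$. The exponent $p$ is chosen after all such constants. Since $n\ge2^p$, we may assume that $n$ exceeds any given absolute constant. Odd dimensions are covered by \cite{BG} and \cite{Co}, so $n$ is even from now on.

Put $R(y,z)=[\nabla_y,\nabla_z]-\nabla_{[y,z]}$ and $R_{abcd}=\la R(e_a,e_b)e_c,e_d\ra$ in an orthonormal basis. Thus $R_{abab}=-K(e_a,e_b)\in[1,\Lambda]$ for $a\neq b$. By Berger's estimate (see \cite[Lemma 2.1]{CLMS}),
\begin{equation}\label{berger}
\|R(y,z)\|\le2\Lambda\quad\text{for unit vectors }y,z.
\end{equation}
For an algebraic curvature tensor $S$ and a symmetric matrix $h$ let
\[(\ric S)_{ac}=\sum_bS_{abcb},\qquad(\mathring Sh)_{ac}=\sum_{b,d}S_{abcd}h_{bd}.\]
Let $[S]$ be the larger of the operator norms of $\ric S$ and $\mathring S$, where symmetric matrices carry the Hilbert--Schmidt norm. In a basis that diagonalizes $h$ we have $\la\mathring Sh,h\ra=\sum S_{abab}h_{aa}h_{bb}$. Write $R=\kappa R^1+A$, where $R^1_{abcd}=\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc}$. Then
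\begin{equation}\label{norms}
\kappa\ge1,\qquad[R]\le\Lambda n,\qquad[A]\le\alpha n,\quad\text{where }\alpha=\alpha(M).
\end{equation}

The normal bundle $N\to T^1M$ has fiber $v^\perp$ over $v$, and the geodesic flow lifts to it by parallel transport. Brin's transitivity group $H\subset SO(n-1)$ is the structure group of the ergodic components of the frame flow. We write $H_v$ for its copy acting on $v^\perp$. The following facts can be found in \cite[Section 3]{CLMS}. The frame flow is ergodic exactly when $H=SO(n-1)$. The vectors and subspaces invariant under $H$ correspond to the smooth flow-invariant sections and subbundles of $N$. The structure group of $TS^{n-1}$ reduces to $H$. Finally, $H$ becomes connected on a finite cover of $M$.

Let $\rho(n)\le2\log_2n+2$ be the Radon--Hurwitz number. A \emph{small subbundle} will mean a smooth flow-invariant subbundle $\cV\subset N$ of rank $1\le r\le\rho(n)-1$ with $\cV(-v)=\cV(v)$.

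\begin{thm}[{\cite[Theorem 3.8]{CLMS}}]\label{thm:CLMS}
If $n>134$ is even and the frame flow is not ergodic, then a finite cover of $M$ has a small subbundle.
\end{thm}

For $n\equiv2\pmod4$ the cited theorem provides an odd invariant unit section, and $\cV$ is its span.

\begin{thm}[{\cite[Theorem 4.1]{GPSU}}]\label{thm:GPSU}
A smooth flow-invariant section over $T^1M$ of the pullback of a tensor bundle of $M$ has a finite expansion in fiberwise spherical harmonics.
\end{thm}

\begin{thm}[Nikolayevsky \cite{Ni}]\label{thm:Ni}
Let $n\ne8,16$. If the Jacobi operator of an algebraic curvature tensor on $\mathbb R^n$ has the same spectrum at all unit vectors $v$, then it equals
\[\eta_0(|v|^2\,\mathrm{Id}-v\otimes v)+\sum_{i=1}^\nu\eta_i\,J_iv\otimes J_iv .\]
Here the $J_i$ are anticommuting orthogonal complex structures, $\nu\le\rho(n)-1$, and $\eta_1,\dots,\eta_\nu\neq0$.
\end{thm}

\begin{thm}[Nagy \cite{Na}]\label{thm:Na}
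A complete simply connected nearly K\"ahler manifold is the product of a K\"ahler manifold and a strict nearly K\"ahler manifold. The second factor has positive Ricci curvature.
\end{thm}

\section{The degree of an invariant subbundle}\label{sec:degree}

Consider fields of polynomials $u(v,w)$ in two vectors $v,w\in T_xM$, homogeneous of degree $k$ in $v$ and $m$ in $w$. Write $\partial_a=\partial/\partial v_a$ and $\partial'_a=\partial/\partial w_a$. We use the Fischer inner product, in which the monomials $v^\mu w^\nu$ are orthogonal with squared norm $\mu!\,\nu!$. Then $\partial_a$ is adjoint to multiplication by $v_a$. Hence, for $u$ of degree $k$ and $h_a$ of degree $k-1$ in $v$,
\begin{equation}\label{fischer}
\sum_a|\partial_au|^2=k|u|^2,\qquad\Big|\sum_av_ah_a\Big|^2\le k\sum_a|h_a|^2,
\end{equation}
and likewise in $w$. It matters that $n$ does not appear in \eqref{fischer}. The $L^2$ norm over $M$ is written $\|\cdot\|$.

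Let $\cH_{k,m}$ be the space of smooth fields of bidegree $(k,m)$ that are harmonic in $v$. Let $\Pi$ be the orthogonal projection onto polynomials harmonic in $v$. Its kernel consists of the multiples of $|v|^2$. Summing over repeated indices, put
\[X=v_a\nabla_a,\quad D=\partial_a\nabla_a,\quad X'=w_a\nabla_a,\quad D'=\partial'_a\nabla_a,\quad X_+=\Pi X.\]
Then $X^*=-D$ and $X'^*=-D'$, and $\Pi$ commutes with $X'$ and $D'$. Curvature acts on polynomials by
\begin{equation}\label{action}
\nabla^2_{ab}-\nabla^2_{ba}=R_{abcd}(v_d\partial_c+w_d\partial'_c).
\end{equation}
For an algebraic curvature tensor $S$ set
\begin{equation}\label{Q}
Q_S=-S_{abcd}\,v_b\partial_av_d\partial_c=(\ric S)_{bc}\,v_b\partial_c-S_{abcd}\,v_bv_d\partial_a\partial_c ,
\end{equation}
and let $Q'_S$ be the same operator in the variable $w$. The twisting term is
\[\Theta=-R_{abcd}\,v_b\partial_a\,w_d\partial'_c .\]

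\begin{lemma}\label{lem:identity}
Let $u\in\cH_{k,m}$ with $k\ge1$. Then
\begin{align}
\|X_+u\|^2&\ge\|\nabla u\|^2+\la Q_Ru,u\ra+\la\Theta u,u\ra,\label{W1}\\
\|X'u\|^2-\|D'u\|^2&=\|\nabla u\|^2+\la Q'_Ru,u\ra+\la\Theta u,u\ra,\label{W2}\\
\|X_+u\|^2+\|D'u\|^2&\ge\la(Q_R-Q'_R)u,u\ra.\label{W3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{action},
\[DX-XD=\nabla^2_{aa}+v_b\partial_a(\nabla^2_{ab}-\nabla^2_{ba})=\nabla^2_{aa}-Q_R-\Theta .\]
So $\|Xu\|^2-\|Du\|^2$ equals the right side of \eqref{W1}. Since $R_{abcd}=R_{cdab}$, the operator $\Theta$ is unchanged when $v$ and $w$ are interchanged, and the same computation gives \eqref{W2}. As $u$ is harmonic in $v$, we have the orthogonal decomposition $Xu=X_+u+|v|^2Du/(n+2k-2)$. Therefore
\[\|Xu\|^2=\|X_+u\|^2+\frac2{n+2k-2}\|Du\|^2\le\|X_+u\|^2+\|Du\|^2,\]
which proves \eqref{W1}. Subtracting \eqref{W2} from \eqref{W1} gives \eqref{W3}.
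\end{proof}

Inequality \eqref{W1} is a form of the twisted Pestov identity \cite{GPSU}, and both \eqref{W1} and \eqref{W2} belong to the general family of Weitzenb\"ock formulas described in \cite{SW}. Their difference \eqref{W3} is useful because its curvature term is controlled by $\ric R$ and $\mathring R$ alone. We first use \eqref{W1} in the standard way, to obtain a bound on the degree that depends on $\Lambda$ only. Put $\lambda_k=k(n+k-2)$, so that $kn\le\lambda_k\le k^2n$ for $k\ge2$.

\begin{lemma}\label{lem:rough}
Let $u\in\cH_{k,m}$ with $k\ge2$. Then $|\la\Theta u,u\ra|\le2m\Lambda\sqrt{n\lambda_k}\,\|u\|^2$ and
\begin{equation}\label{rough}
\|X_+u\|^2\ge\|\nabla u\|^2+\big(\lambda_k-2m\Lambda\sqrt{n\lambda_k}\big)\|u\|^2 .
\end{equation}
In particular, if $u\ne0$ and $X_+u=0$, then $k\le4m^2\Lambda^2$.
\end{lemma}

\begin{proof}
The operators $Q_R$ and $\Theta$ act on the variable $v$ through the rotation fields $v_b\partial_a-v_a\partial_b$, so they preserve harmonic polynomials. On these the Fischer product is a constant multiple of the $L^2$ product on the sphere $|v|=1$, and we compute with the latter. Let $\operatorname{grad}$ be the gradient on the sphere. Summing over the coefficients in $w$, we get
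\[\int\la Q_Ru,u\ra=\int R(\operatorname{grad}u,v,\operatorname{grad}u,v)\ge\int|\operatorname{grad}u|^2=\lambda_k\int|u|^2 .\]
Also $\la\Theta u,u\ra=\sum_a\la(\operatorname{grad}u)_a,R(e_a,v)u\ra$ at each point of the sphere, where $R(e_a,v)$ acts on the variable $w$. The radial derivative drops out because $R(v,v)=0$. By \eqref{berger} this action has norm at most $2m\Lambda$. The Cauchy--Schwarz inequality gives the bound on $\Theta$, and \eqref{rough} follows from \eqref{W1}.
\end{proof}

For the rest of this section $m\le2$ and $2\le k\le16\Lambda^2$, so that $k\lesssim1$. We need the two commutators
\[B=XX'-X'X,\qquad C=XD'-D'X .\]
Call $u\in\cH_{k,m}$ \emph{normal} if $\Pi(v_a\partial'_au)=0$ and $\partial'_a\partial'_au=0$. If $u$ is normal, then so is $D'u$.

\begin{lemma}\label{lem:comm}
\emph{(a)} $|Bu|\lesssim n|u|$ on $\cH_{k,0}$, and $|Cu|\lesssim n|u|$ on $\cH_{k,m}$.

\emph{(b)} If $u\in\cH_{k,m}$ is normal, then $|\Pi Cu|\lesssim\alpha n|u|$.

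\emph{(c)} If $k\ge4$ and \eqref{star} holds, then $\la(Q_R-Q'_R)u,u\ra\ge n\|u\|^2$ on $\cH_{k,m}$.
\end{lemma}

\begin{proof}
For $m=0$, formula \eqref{action} gives $Bu=R_{abcd}\,v_av_dw_b\partial_cu$. By \eqref{fischer} and \eqref{berger},
\[|Bu|^2\le k(k+1)\sum_{a,b,d}\Big|\sum_cR_{abcd}\partial_cu\Big|^2\le4\Lambda^2k^2(k+1)n^2|u|^2 .\]
Similarly $C=C_R$, where
\[C_S=S_{abcd}\,v_av_d\,\partial'_b\partial_c+(\ric S)_{ac}\,v_a\partial'_c+S_{abcd}\,v_aw_d\,\partial'_b\partial'_c .\]
For symmetric $h$ we have $S_{abcd}h_{bc}=-(\mathring Sh)_{ad}$. For skew $h$ the same expression is skew in $a,d$, and so vanishes against $v_av_d$. Thus the first and third terms of $C_S$ involve $S$ only through $\mathring S$, and \eqref{fischer} gives $|C_Su|\lesssim[S]\,|u|$. Together with \eqref{norms} this proves (a). For constant curvature,
\[C_{R^1}u=(n+k+m-2)\,v_a\partial'_au-\la v,w\ra\,\partial'_a\partial'_au-|v|^2\partial_a\partial'_au .\]
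Hence $\Pi Cu=\Pi C_Au$ for normal $u$, which proves (b).

Finally, $Q_{R^1}=\lambda_k\ge4n$ on $\cH_{k,m}$ when $k\geq 4$, while
\[Q'_{R^1}=m(n+m-2)-|w|^2\partial'_a\partial'_a\le2n.\]
By \eqref{Q} and \eqref{fischer}, the quadratic forms of $Q_A$ and $Q'_A$ are bounded by $k^2[A]$ and $m^2[A]$. So $Q_R-Q'_R\ge2n-(k^2+4)\alpha n$, which is at least $n$ for $p$ large.
\end{proof}

For $m=0$, Lemma \ref{lem:rough} says that $X_+$ is bounded below from $H^1$ to $L^2$. We need the corresponding statement one derivative lower. It is an analogue of the inequality of Ne\v cas \cite{Ne}. Its constant must be independent of the dimension and of the derivatives of the curvature.

\begin{lemma}\label{lem:necas}
Let $\sigma\in\cH_{k,0}$, and suppose that $X_+\sigma=D'g+h$ with $g\in\cH_{k+1,1}$ and $h\in\cH_{k+1,0}$. Then
\[\|\sigma\|\lesssim E,\qquad\text{where }E=\|g\|+n^{-1/2}\|h\| .\]
\end{lemma}

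\begin{proof}
On fields with $m=0$ we have $|X'\varphi|=|\nabla\varphi|$, and $\Delta=-D'X'$ is the connection Laplacian. For a number $\mu>0$ to be chosen, solve $(\Delta+\mu)\varphi=\sigma$ in $\cH_{k,0}$. Put $u=X'\varphi$ and $\chi=X_+\varphi$. By \eqref{rough},
\begin{equation}\label{chi}
\|u\|^2+n\|\varphi\|^2\le\|\chi\|^2 .
\end{equation}
Lemma \ref{lem:comm}(a) then provides a number $c\lesssim1$, independent of $\mu$, such that
\[\|B\varphi\|\le c\sqrt n\,\|\chi\|,\qquad\|Cu\|\le cn\|\chi\| .\]
From $X\Delta\varphi=-(D'X+C)X'\varphi=\Delta X\varphi-D'B\varphi-Cu$ we obtain
\[(\Delta+\mu)\chi=D'(g+\Pi B\varphi)+h+\Pi Cu .\]
Pair this with $\chi$ and integrate by parts:
\begin{align*}
\|\nabla\chi\|^2+\mu\|\chi\|^2&\le(\|g\|+c\sqrt n\|\chi\|)\,\|\nabla\chi\|+(\|h\|+cn\|\chi\|)\,\|\chi\|\\
&\le\tfrac12\|\nabla\chi\|^2+E^2+(c^2+c+1)n\|\chi\|^2 .
\end{align*}
Choose $\mu=(c^2+c+2)n$. Then $\|\nabla\chi\|+\sqrt n\|\chi\|\lesssim E$, and \eqref{chi} gives
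\[\sqrt n\|u\|+\mu\|\varphi\|\lesssim E.\]

Next, $X_+u=X'\chi+\Pi B\varphi$ has norm $\lesssim E$. Applying \eqref{rough} to $u\in\cH_{k,1}$ yields $\|\nabla u\|\lesssim E$. For $m=1$ we have $Q'_R\ge0$ and $\|X'u\|^2\le2\|\nabla u\|^2$. So \eqref{W2} and the bound on $\Theta$ show that $\|D'u\|\lesssim E$. Since $\sigma=-D'u+\mu\varphi$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:degree}
Assume \eqref{star}. The orthogonal projector $P(v)$ of $T_xM$ onto the fiber $\cV(v)$ of a small subbundle is the restriction to unit vectors of a homogeneous quadratic polynomial $\Phi(v)$.
\end{prop}

\begin{proof}
The projector is even, and by Theorem \ref{thm:GPSU} it has a highest nonzero harmonic component $P_k$. We must exclude $k\ge4$. Suppose that $k\ge4$, and put
\[u_0(v,w)=\la P_k(v)w,w\ra\in\cH_{k,2},\qquad u_1=D'u_0,\qquad u_2=D'u_1 .\]
The component of degree $k+1$ of the invariance equation $XP=0$ is $X_+u_0=0$. So $k\le16\Lambda^2$ by Lemma \ref{lem:rough}. Since $P(v)v=0$ and $\tr P$ is constant, $u_0$ is normal, and hence so is $u_1$. With $g=\Pi Cu_0$ and $h=\Pi Cu_1$ we have
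\[X_+u_1=g,\qquad X_+u_2=D'g+h .\]
Apply \eqref{W3} and Lemma \ref{lem:comm}(c) to $u_0$ and to $u_1$:
\begin{equation}\label{chain}
n\|u_0\|^2\le\|u_1\|^2,\qquad n\|u_1\|^2\le\|g\|^2+\|u_2\|^2 .
\end{equation}
Lemma \ref{lem:comm}(b) and the first inequality give $\|g\|+n^{-1/2}\|h\|\lesssim\alpha\sqrt n\|u_1\|$. By Lemma \ref{lem:necas} the same bound holds for $\|u_2\|$. The second inequality in \eqref{chain} now reads $\|u_1\|\lesssim\alpha\|u_1\|$. For $p$ large this forces $u_1=0$. Then $u_0=0$, a contradiction.
\end{proof}

\section{Quadratic projectors and special holonomy}\label{sec:quadratic}

Quadratic projectors do occur at and below $1/4$-pinching, so they have to be classified. This section makes no use of the bound on $\alpha(M)$.

\begin{prop}\label{prop:quadratic}
Let $n\ge(2\Lambda)^p$, and let $\cV$ be a small subbundle of rank $r$ with quadratic projector. Put
\[\cE_x=\{J\in\operatorname{End}(T_xM):Jv\in\cV(v)\text{ for all unit }v\in T_xM\}.\]
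Then $\cE$ is a parallel subbundle and $\cV(v)=\cE v$. Either $r=1$ and $\cE$ is spanned on $\tilde M$ by a K\"ahler structure, or $r=3$ and $\cE$ is a quaternion-K\"ahler structure.
\end{prop}

We prepare the proof with two lemmas. The polynomial $\Phi$ takes symmetric values and satisfies $\Phi(v)v=0$, so it is the Jacobi operator of an algebraic curvature tensor. On $v^\perp$ its eigenvalues are $1$ and $0$, with multiplicities $r$ and $n-1-r$. Comparing multiplicities in Theorem \ref{thm:Ni}, we find that at each point
\[\Phi(v)=\sum_{i=1}^rJ_iv\otimes J_iv,\qquad J_i^*=-J_i,\qquad J_iJ_j+J_jJ_i=-2\delta_{ij}.\]

\begin{lemma}\label{lem:divide}
If a homogeneous polynomial map $g:T_xM\to T_xM$ satisfies $g(v)\in\cV(v)$ for all unit $v$, then $g(v)=\sum c_i(v)J_iv$ with polynomial coefficients $c_i$.
\end{lemma}

\begin{proof}
We have $|v|^2g(v)=\sum\la g(v),J_iv\ra J_iv$. Choose orthonormal vectors $y,z$ with $z\perp J_iJ_jy$ for all $i,j$. This is possible because $r^2<n$. At the null vector $\zeta=y+\sqrt{-1}\,z$ the vectors $J_i\zeta$ are Hermitian orthogonal. They are therefore independent on a Zariski dense subset of the null cone, which is irreducible. So each $\la g(v),J_iv\ra$ vanishes on that cone and is divisible by $|v|^2$.
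\end{proof}

For linear $g$ the lemma says that $\cE_x$ is the span of the $J_i$. Thus $\cE$ is cut out by smooth linear equations of constant rank, and the $J_i$ can be chosen smoothly near any point. Invariance of $\cV$ means that $(\nabla_vJ_i)v\in\cV(v)$. By the lemma,
\[(\nabla_vJ_i)v=\sum_jc_{ij}(v)J_jv\]
for some $1$-forms $c_{ij}$. Differentiating $\la J_iv,J_jv\ra=\delta_{ij}$ along geodesics gives $c_{ij}=-c_{ji}$. So the $c_{ij}$ define a metric connection on $\cE$, and we write $F_{ij}=-F_{ji}$ for its curvature forms. Couple it to the Levi-Civita connection to get a connection $\hn$ on $\cE^*\otimes\operatorname{End}(TM)$. The derivative of the inclusion of $\cE$ has components
\[T_i(y)=\nabla_yJ_i-\sum_jc_{ij}(y)J_j .\]
Each $T_i(y)$ is skew and $T_i(y)y=0$, so $\la T_i(\cdot)\,\cdot,\cdot\ra$ is a $3$-form. Differentiating the Clifford relations shows that $T_i(y)$ anticommutes with $J_i$, and that
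\begin{equation}\label{gij}
g_{ij}(y):=T_i(y)J_jy=-g_{ji}(y).
\end{equation}
The next lemma is a twisted version of an identity of Gray \cite{Gr}.

\begin{lemma}\label{lem:gray}
For all $y,z\in T_xM$,
\begin{equation}\label{gray}
|T_i(y)z|^2=R(y,z,J_iy,J_iz)-R(y,z,y,z)+\sum_lF_{il}(y,z)\la J_iJ_ly,z\ra .
\end{equation}
\end{lemma}

\begin{proof}
Let $U(y,z)=(\hn_yT_i)(z)$. The Ricci identity is
\[U(y,z)-U(z,y)=[R(y,z),J_i]-\sum_lF_{il}(y,z)J_l .\]
Apply both sides to $y$ and pair with $J_iz$. The right side becomes the right side of \eqref{gray}. Because $\hn_yT_i$ and $\hn_zT_i$ are $3$-forms, the left side becomes $-\la U(y,y)z,J_iz\ra$. Differentiating the Clifford relations twice gives $U(y,y)J_i+J_iU(y,y)=-2T_i(y)^2$, so this number equals $|T_i(y)z|^2$.
\end{proof}

We shall average \eqref{gray}. For an orthogonal map $J$ put
\[s(J)=\sum_{a,b}R(e_a,e_b,Je_a,Je_b),\qquad s=s(\mathrm{Id}).\]
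Then $|s(J)|\le2\Lambda n^2$ and $s\ge n(n-1)$. Let $I,J$ be anticommuting orthogonal complex structures, and let $\bE$ denote expectation over a standard Gaussian vector $y$. The first Bianchi identity gives $\sum R(e_a,Ie_a,e_b,Ie_b)=2s(I)$. Summing over the three pairings of the four copies of $y$, we find
\begin{equation}\label{wick}
\begin{aligned}
\bE\,R(y,Iy,y,Iy)&=2s(I)+s+s(I),\\
\bE\,R(y,Iy,Jy,JIy)&=-2s(I)+s(J)+s(JI).
\end{aligned}
\end{equation}
When all $T_i$ vanish, the computations below reduce to familiar ones for parallel Clifford structures; compare \cite{MS}.

\begin{proof}[Proof of Proposition \ref{prop:quadratic}]
\emph{The case $r=1$.} Here $J_1$ is a nearly K\"ahler structure on $\tilde M$. Since $\Ric<0$, it is K\"ahler by Theorem \ref{thm:Na}.

\medskip
\emph{The case $r\ne1,3$.} We show that this case does not occur. For distinct $i,j,l$ the symmetric endomorphism $J_iJ_jJ_l$ has trace zero, since it anticommutes with a fourth generator. Put
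\[t_i=\sum_{a,b}|T_i(e_a)e_b|^2,\qquad f_{ij}=\sum_aF_{ij}(e_a,J_iJ_je_a).\]
First sum \eqref{gray} over $y=e_a$ and $z=e_b$. Then, for $j\ne i$, take its expectation with $z=J_jy$ and with $z=J_iJ_jy$. The last two choices have the same left side, because $T_i(y)$ anticommutes with $J_i$. By \eqref{wick},
\begin{align}
t_i&=s(J_i)-s+\textstyle\sum_lf_{il},\label{A}\\
\bE|g_{ij}|^2&=s(J_i)+s(J_iJ_j)-5s(J_j)-s+2\textstyle\sum_{l\ne j}f_{il},\label{B}\\
\bE|g_{ij}|^2&=s(J_i)+s(J_j)-5s(J_iJ_j)-s+(n+2)f_{ij}.\label{C}
\end{align}
Subtracting \eqref{B} from \eqref{C} and using $n\ge4r$ shows that $\max|f_{ij}|=O(\Lambda n)$. Here and below the constants in $O(\cdot)$ are absolute.

Let $I=J_iJ_j$ with $i\ne j$. These are the components of a section of $\Lambda^2\cE^*\otimes\operatorname{End}(TM)$, whose derivative is $\hn_yI=T_i(y)J_j+J_iT_j(y)$. Put
\[d=\Big|\sum_a(\hn_aI)e_a\Big|^2,\qquad q=\sum_{a,b}|(\hn_aI)e_b|^2,\qquad q'=\sum_{a,b}\la(\hn_aI)e_b,(\hn_bI)e_a\ra .\]
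Then $|q'|\le q\le2t_i+2t_j$. Since $(\hn_yI)y=g_{ij}(y)$, we also have $\bE|g_{ij}|^2=d+q+q'$. Let $\operatorname{av}$ denote the average over all pairs $i\ne j$ and over $M$. Integration by parts and the Ricci identity give
\begin{align*}
\operatorname{av}(d-q')&=\operatorname{av}\sum_{a,b}\la(\hn^2_{ab}I-\hn^2_{ba}I)e_a,Ie_b\ra\\
&=\operatorname{av}\big(s(I)-s\big)+O(r\Lambda n).
\end{align*}
Indeed, the curvature of $\cE$ contributes at most $2r$ terms, each of the form $\pm f_{il}$ or $\pm f_{jl}$. Subtract this from the average of \eqref{B} and use \eqref{A}:
\[\operatorname{av}(q+2q')=-4\operatorname{av}(s+t_i)+O(r\Lambda n).\]
The left side is at least $-\operatorname{av}q\ge-4\operatorname{av}t_i$. Hence $n(n-1)\le\operatorname{av}s=O(r\Lambda n)$. As $r=O(\log n)$ and $n\ge(2\Lambda)^p$, this is impossible for $p$ large.

\medskip
\emph{The case $r=3$.} Fix a point. The symmetric involution $J_1J_2J_3$ commutes with each $J_i$. So $T_xM=V_+\oplus V_-$ orthogonally, where on $V_\pm$ we have $J_1J_2=\pm J_3$ and its cyclic permutations. For $y\in V_+$, the anticommutation of $T_i(y)$ with $J_i$ and \eqref{gij} give
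\[g_{13}=-J_1g_{12},\qquad g_{23}=-J_2g_{12},\qquad g_{23}=-J_3g_{13}.\]
Thus $(J_3J_1+J_2)g_{12}(y)=0$, that is, $g_{12}(y)\in V_-$. Replacing $J_3$ by $-J_3$ interchanges the two summands, so
\begin{equation}\label{swap}
g_{ij}(V_\pm)\subset V_\mp .
\end{equation}

Suppose that both summands are nonzero, of dimensions $n_\pm\ge4$. For signs $\beta,\beta'$ define $s_{\beta\beta'}(J)$ like $s(J)$, with $e_a$ running over a basis of $V_\beta$ and $e_b$ over a basis of $V_{\beta'}$. Let $s_{\beta\beta'}=s_{\beta\beta'}(\mathrm{Id})>0$, and let $s^*_{\beta\beta'}$ be the mean of $s_{\beta\beta'}(J_i)$ over $i$. The mean of $s_{\beta\beta'}(J_iJ_j)$ over $i\neq j$ is then $\beta\beta's^*_{\beta\beta'}$. Let $f_\beta$ be the mean over $i\ne j$ of the part of the sum $f_{ij}$ that comes from $V_\beta$. Summing \eqref{gray} over bases of $V_\beta$ and $V_{\beta'}$ gives
\begin{equation}\label{A3}
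s^*_{\beta\beta}\ge s_{\beta\beta}-2f_\beta,\qquad s^*_{+-}\ge s_{+-}>0 .
\end{equation}
Now put $y=y_++y_-$ and $z=J_jy$ in \eqref{gray}, with $\{i,j,l\}=\{1,2,3\}$. The last term is
\[F_{il}\big(y,J_iJ_l(y_+-y_-)\big)\,\big(|y_+|^2-|y_-|^2\big).\]
Separate the bidegrees in $(y_+,y_-)$, take expectations as in \eqref{wick}, and average over $i\ne j$. The part of degree four in $y_\beta$ gives
\[0\le-3s^*_{\beta\beta}-s_{\beta\beta}+(n_\beta+2)f_\beta .\]
By \eqref{A3} it follows that $(n_\beta+8)f_\beta\ge4s_{\beta\beta}>0$. The part of $|g_{ij}(y)|^2$ of bidegree $(2,2)$ is a square plus $2\la g_{ij}(y_+),g_{ij}(y_-)\ra$, and this inner product vanishes by \eqref{swap}. Hence
\[0\le-10s^*_{+-}-2s_{+-}-n_-f_+-n_+f_- .\]
Every term on the right is negative, a contradiction.

We may therefore assume that $V_-=0$. Then the $J_i$ satisfy the quaternion relations, and $g_{ij}=0$ by \eqref{swap}. Let $\tau$ be the $3$-form of $T_i$. Polarizing $T_i(y)J_jy=0$ shows that each $J_j$ can be moved from any argument of $\tau$ to any other. So
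\[\tau(J_1J_2y,z,z')=\tau(y,J_1z,J_2z')=\tau(J_2J_1y,z,z'),\]
and $\tau=0$. Thus $\cE$ is parallel, and it is a quaternion-K\"ahler structure.
\end{proof}

The first theorem and its corollaries now follow.

\begin{proof}[Proof of Theorem 1]
Condition \eqref{star} passes to finite covers. If the frame flow is not ergodic, Theorem \ref{thm:CLMS} gives a small subbundle on such a cover. Its projector is quadratic by Proposition \ref{prop:degree}. By Proposition \ref{prop:quadratic}, $\tilde M$ is K\"ahler or quaternion-K\"ahler.
\end{proof}

\begin{proof}[Proof of the corollaries]
The trace norm of a symmetric matrix bounds the sum of the absolute values of its diagonal entries. So under the hypothesis of Corollary 1, $\sum_{j\ne i}|K(e_i,e_j)-c|\le\varepsilon n$ for every $i$. Averaging gives $(n-1)|\kappa+c|\le\varepsilon n$. Each row of \eqref{matrix} therefore has $\ell^1$ norm at most $2\varepsilon n$, and $\alpha(M)\le2\varepsilon$. For the two Ricci conditions take $c=-1$ and $c=-\Lambda$.

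In Corollary 2 we have $\sum_i|\mu_i(v)+1|\le n^\gamma$. Corollary 1 applies with $\Lambda=2n^\gamma$ when $\gamma=1/(2p+2)$ and $n$ is large.
\end{proof}

\section{The transitivity group and parallel fields}\label{sec:rank}

Constantine's argument turns transitivity of $H$ into a statement about curvature. To use it when the frame flow is not ergodic, we show that $H$ is still transitive on the spheres of two complementary subspaces.

\begin{lemma}\label{lem:H}
Assume \eqref{star}. After passing to a finite cover, either $H=SO(n-1)$, or there is an invariant orthogonal splitting $N=\cV\oplus\cW$ such that:

\emph{(a)} $\cV(v)=\cE v$ for a K\"ahler or quaternion-K\"ahler structure $\cE$;

\emph{(b)} some subgroup of $H_v$ fixes $\cV(v)$ pointwise and is transitive on the unit sphere of $\cW(v)$;

\emph{(c)} in the quaternion-K\"ahler case, $H_v$ is transitive on the unit sphere of $\cV(v)$.
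\end{lemma}

\begin{proof}
We may assume that $H$ is connected and proper. If $n\equiv2\pmod4$, the proof of Theorem 1 shows that a finite cover is K\"ahler, of odd complex dimension. Its unitary frame flow is ergodic by \cite{BG}. So $H=U(n/2-1)$ on that cover, and the lemma holds.

Let $4\mid n$. Then $\pi_{n-2}(SO(n))=0$, and $\pi_{n-2}(SO(n-1))\cong\mathbb Z/2$ is generated by the class of $TS^{n-1}$. This class comes from $\pi_{n-2}(H)$, which is the direct sum of the homotopy groups of the simple factors. So the structure group of $TS^{n-1}$ reduces to a single simply connected simple factor $G$. By \cite[Proposition 3.1]{CC} and Adams's theorem \cite{Ad}, $\dim G\ge n-1-\rho(n)$. For large $n$ this excludes the exceptional groups. It also excludes actions of $Spin(j)$ that do not descend to $SO(j)$, since for these $j=O(\log n)$.

\v Cadek and Crabb \cite[Theorem 2.1]{CC} show that, for $n>16$, a reduction of $TS^{n-1}$ to $SO(j)$, $SU(j)$ or $Sp(j)$ is given by the standard representation $W$ plus a trivial representation $V$. Here $\dim V\le\rho(n)-1$ by Adams's theorem, and $V\neq0$ because $H$ is proper. The image of $G$ is normal in $H$, so $H$ preserves $V$ and $W$. This gives the splitting and (b).

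The invariant subbundle $v\mapsto\cV(-v)$ corresponds to an $H$-invariant subspace of dimension less than $\dim W$. Its projection to the irreducible $G$-module $W$ vanishes, so $\cV(-v)=\cV(v)$. Thus $\cV$ is small, and Propositions \ref{prop:degree} and \ref{prop:quadratic} give (a).

For (c) we use Alekseevskii's decomposition (see \cite{Sa}) of a quaternion-K\"ahler curvature tensor of negative scalar curvature:
\begin{equation}\label{alek}
R=c\,R_{\mathbb H}+R' .
\end{equation}
Here $c>0$ is constant, $R_{\mathbb H}$ is the curvature tensor of quaternionic hyperbolic space, and $R'$ is Ricci-flat and commutes with $\cE$. In particular $\cE$ has no nonzero local parallel section. If (c) failed, the connected group $H$ would fix a nonzero vector in $V=\mathbb R^3$. The space of invariant sections of $\cV$ would then be nonzero. It is preserved by $f(v)\mapsto f(-v)$, so it would contain a nonzero section that is even or odd. This section spans a small subbundle of rank one. By the two propositions that subbundle is $\mathbb RJv$ with $J$ parallel on $\tilde M$. But $Jv\in\cV(v)$ means that $J\in\cE$, a contradiction.
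\end{proof}

\begin{proof}[Proof of Theorem 2]
Pass to the cover of Lemma \ref{lem:H}. By \cite[Proposition 3.4]{Co}, for almost every $v$ there is a unit vector $w\perp v$ with
\[K(v,hw)=-a^2\qquad\text{for all }h\in H_v .\]
If $H=SO(n-1)$, the curvature is constant, as in \cite{Co}. Otherwise write $w=w_0+w_1\in\cV(v)\oplus\cW(v)$. If $w_1=0$, Lemma \ref{lem:H} gives
\begin{itemize}
\item[(i)] $K(v,Jv)=-a^2$ for every complex structure $J\in\cE$.
\end{itemize}
If $w_1\ne0$, then $K(v,w_0\pm w')=-a^2$ for all $w'\in\cW(v)$ with $|w'|=|w_1|$. Adding the two equations gives
\begin{itemize}
\item[(ii)] $K(v,\cdot)$ is constant on the unit sphere of $\cW(v)$.
\end{itemize}
Both conditions are real algebraic in $v$. So for almost every $x$, one of them holds for all unit vectors at $x$. Fix such an $x$ and a complex structure $J\in\cE_x$. Let $R'$ be as in \eqref{alek} in the quaternionic case, and let $R'=R$ in the K\"ahler case. In both cases $R'$ is a K\"ahler curvature tensor for $J$.

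We claim that $\eta(v)=R'(v,Jv,v,Jv)$ is constant on unit vectors. Under (i) this is immediate. Under (ii), $R'(v,w,v,w)=b(v)$ for all unit $w\in\cW(v)$, for some function $b$. The relation $w\in\cW(v)$ is symmetric, and any two of the spaces $\cW(v)$ meet nontrivially, so $b$ is constant. We now follow a standard computation of K\"ahler geometry (compare \cite{CO}). For unit $w\in\cW(v)$ the Bianchi identity gives $R'(v,Jv,w,Jw)=2b$. Apply this to the pair $(v\pm w)/\sqrt2$ and expand:
\[8b=\eta(v)+\eta(w)+2R'(v,Jv,w,Jw)-4R'(v,Jw,v,Jw)=\eta(v)+\eta(w).\]
Every $v$ belongs to a triple of unit vectors in which each lies in the space $\cW$ of the other two. Hence $\eta\equiv4b$, which proves the claim.

In the K\"ahler case, continuity shows that the holomorphic sectional curvature is constant at every point, and $M$ is a complex space form by Schur's lemma. In the quaternionic case $R'$ is Ricci-flat and has constant holomorphic sectional curvature, so it vanishes. Then $R=cR_{\mathbb H}$ is parallel.
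\end{proof}

\section{Conclusion}\label{sec:conclusion}

We end with some remarks on the scope of these results. For large $n$, condition \eqref{star} holds, after scaling, on a $C^2$ neighborhood of every real, complex or quaternionic hyperbolic metric. It also holds for metrics far from these. Let $J$ be an orthogonal complex structure on one tangent space of a closed hyperbolic manifold, and put
\[S_{abcd}=t\,(J_{ac}J_{bd}-J_{ad}J_{bc}+2J_{ab}J_{cd}).\]
In normal coordinates add $\frac13\psi(|x|)S_{acbd}x^cx^d$ to the metric $g_{ab}$. Here $0\le\psi\le1$ is a cutoff with small support that equals $1$ near $0$, chosen so that $|x||\psi'|+|x|^2|\psi''|$ is small. The new curvature tensor is as close as we wish to $R^1+\psi S$, whose Jacobi operators differ from the hyperbolic ones in a single eigenvalue, namely $-1-3t\psi$. For $t=n^\gamma/6$, a slight rescaling of this metric satisfies the hypotheses of Corollary 2, and so do all $C^2$-nearby metrics. Their pinching is about $2n^{-\gamma}$, and their curvature operators have eigenvalues of both signs.

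We have not proved Brin's holonomy conjecture in full. Theorem 1 says nothing in low dimensions, and it does not contain the theorem of Zhang and Zhang, since a $1/4$-pinched metric need not have small anisotropy. The bound on $\alpha(M)$ enters only through Lemma \ref{lem:comm}(b) and (c), in the proof that the projector is quadratic. Any other proof of Proposition \ref{prop:degree} would therefore remove it from both theorems, leaving an arbitrary pinching constant and a sufficiently large dimension as the only assumptions.

\begin{thebibliography}{99}
\small
\bibitem{Ad} J. F. Adams, Vector fields on spheres, \emph{Ann. of Math.} 75 (1962).
\bibitem{Ba} W. Ballmann, Nonpositively curved manifolds of higher rank, \emph{Ann. of Math.} 122 (1985).
\bibitem{Br} M. Brin, Ergodic theory of frame flows, in \emph{Ergodic Theory and Dynamical Systems II}, Progr. Math. 21, Birkh\"auser, 1982.
\bibitem{BG} M. Brin and M. Gromov, On the ergodicity of frame flows, \emph{Invent. Math.} 60 (1980).
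\bibitem{BK} M. Brin and H. Karcher, Frame flows on manifolds with pinched negative curvature, \emph{Compositio Math.} 52 (1984).
\bibitem{BP} K. Burns and M. Pollicott, Stable ergodicity and frame flows, \emph{Geom. Dedicata} 98 (2003).
\bibitem{BS} K. Burns and R. Spatzier, Manifolds of nonpositive curvature and their buildings, \emph{Publ. Math. IH\'ES} 65 (1987).
\bibitem{CC} M. \v Cadek and M. Crabb, $G$-structures on spheres, \emph{Proc. London Math. Soc.} 93 (2006); arXiv:math/0510149.
\bibitem{CLMS} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, On the ergodicity of the frame flow on even-dimensional manifolds, \emph{Invent. Math.} 238 (2024); arXiv:2111.14811.
\bibitem{CO} B.-Y. Chen and K. Ogiue, Some characterizations of complex space forms, \emph{Duke Math. J.} 40 (1973).
\bibitem{CNS} C. Connell, T. Nguyen and R. Spatzier, Hyperbolic rank rigidity for manifolds of $\frac14$-pinched negative curvature, \emph{Ergodic Theory Dynam. Systems} 40 (2020); arXiv:1705.02437.
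\bibitem{Co} D. Constantine, Consequences of ergodic frame flow for rank rigidity in negative curvature, arXiv:math/0612568 (2006).
\bibitem{Gr} A. Gray, Nearly K\"ahler manifolds, \emph{J. Differential Geom.} 4 (1970).
\bibitem{GPSU} C. Guillarmou, G. Paternain, M. Salo and G. Uhlmann, The X-ray transform for connections in negative curvature, \emph{Comm. Math. Phys.} 343 (2016); arXiv:1502.04720.
\bibitem{Ha} U. Hamenst\"adt, A geometric characterization of negatively curved locally symmetric spaces, \emph{J. Differential Geom.} 34 (1991).
\bibitem{MS} A. Moroianu and U. Semmelmann, Clifford structures on Riemannian manifolds, \emph{Adv. Math.} 228 (2011).
\bibitem{Na} P.-A. Nagy, On nearly-K\"ahler geometry, \emph{Ann. Global Anal. Geom.} 22 (2002); arXiv:math/0110065.
\bibitem{Ne} J. Ne\v cas, Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivit\'e des formes formellement positives, in \emph{\'Equations aux d\'eriv\'ees partielles}, Presses Univ. Montr\'eal, 1966.
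\bibitem{Ni} Y. Nikolayevsky, Osserman conjecture in dimension $n\ne8,16$, \emph{Math. Ann.} 331 (2005); arXiv:math/0204258.
\bibitem{Sa} S. Salamon, Quaternionic K\"ahler manifolds, \emph{Invent. Math.} 67 (1982).
\bibitem{SW} U. Semmelmann and G. Weingart, The Weitzenb\"ock machine, \emph{Compos. Math.} 146 (2010).
\bibitem{ZZ} H. Zhang and S. Zhang, Pinching and tensorial rigidity for ergodicity of frame flows, arXiv:2608.09600 (2026).
\end{thebibliography}

\end{document}
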